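\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rP}{\operatorname{P}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
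\newcommand{\otmin}{\otimes_{\min}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}

\begin{document}
\begin{center}
{\LARGE\bf W$^*$-superrigidity for lattices in $\SL(n,\R)$ \vspace{0.5ex}\\
acting on $\R^n$ and on the projective space}
\end{center}
\begin{center}
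Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $\Gamma$ be any lattice in $\SL(n,\R)$, $n \geq 5$. We prove that the II$_\infty$ factor $\rL^\infty(\R^n) \rtimes \Gamma$, and the type III factors given by the actions of $\Gamma$ on the sphere and on the projective space, have a unique group measure space Cartan subalgebra. So, up to the ambiguity caused by $-1$, these actions are W$^*$-superrigid. We also classify the factors associated with $\R^n$ and with the projective space, and compute the outer automorphism group of $\rL^\infty(\R^n) \rtimes \Gamma$. The proof combines a higher rank solidity theorem with the cocycle superrigidity theorem of Popa and Vaes.
\end{abstract}

\section{Introduction and statement of main results}

An essentially free ergodic action is W$^*$-superrigid when it can be reconstructed from its crossed product von Neumann algebra. Since the first examples \cite{Pe09,PV09,Io10}, such a result consists of two halves: the action is orbit equivalence (OE) superrigid, and the crossed product has only one group measure space Cartan subalgebra. For lattices $\Gamma < \SL(n,\R)$ acting on $\R^n$ and on the projective space $\rP^{n-1}(\R)$, the first half was proven by Popa and Vaes in \cite{PV08}. In this paper, we prove the second half.

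The main uniqueness theorems for Cartan subalgebras \cite{OP07,PV11,PV12}, and their extensions to non-singular actions and locally compact groups \cite{HV12,BDV17}, rely on weak amenability. So do the W$^*$-superrigid infinite measure preserving actions of \cite{DV21}. Lattices in $\SL(n,\R)$, $n \geq 3$, are not weakly amenable, and we need a different method.

\begin{definition}
A subalgebra $B$ of a factor $M$ is a \emph{group measure space Cartan subalgebra} if $B \subset M$ is isomorphic with $\rL^\infty(Y) \subset \rL^\infty(Y) \rtimes \Lambda$ for some essentially free, ergodic, non-singular action of a countable group $\Lambda$. Two factors are \emph{stably isomorphic} if they become isomorphic after tensoring with $\B(\ell^2(\N))$.
\end{definition}

\begin{theorem}\label{thm.cartan}
Let $n \geq 5$, let $\Gamma < \SL(n,\R)$ be a lattice and let $T < \R^*$ be a closed subgroup. Put $\Gamma_T = \Gamma/(\Gamma \cap T)$. Every group measure space Cartan subalgebra of $\rL^\infty(\R^n/T) \rtimes \Gamma_T$ is unitarily conjugate to $\rL^\infty(\R^n/T)$.
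\end{theorem}

The subgroups $T = \{1\}$, $\R_+$ and $\R^*$ give the linear action, of type II$_\infty$, and the actions on the sphere $S^{n-1}$ and on $\rP^{n-1}(\R)$, of type III$_1$. The infinite cyclic subgroups give actions of type III$_\lambda$, for every $0 < \lambda < 1$. Together with \cite{PV08}, we get the following. Inductions of actions are defined in \cite[Definition 1.4]{PV08}.

\begin{theorem}\label{thm.superrigid}
Let $n \geq 5$ and let $\Gamma < \SL(n,\R)$ be a lattice, with image $\overline{\Gamma}$ in $\PSL(n,\R)$. Let $\Lambda \actson Y$ be any essentially free, ergodic, non-singular action of a countable group and put $P = \rL^\infty(Y) \rtimes \Lambda$.
\begin{enumerate}
\item $P$ is stably isomorphic with $\rL^\infty(\R^n) \rtimes \Gamma$ if and only if $\Lambda \actson Y$ is conjugate to an induction of $\Gamma \actson \R^n$ or, in case $-1 \in \Gamma$, of $\overline{\Gamma} \actson \R^n/\{\pm 1\}$.
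\item $P$ is stably isomorphic with $\rL^\infty(S^{n-1}) \rtimes \Gamma$ if and only if $\Lambda \actson Y$ is conjugate to an induction of $\Gamma \actson S^{n-1}$ or, in case $-1 \in \Gamma$, of $\overline{\Gamma} \actson \rP^{n-1}(\R)$.
\item $P$ is stably isomorphic with $\rL^\infty(\rP^{n-1}(\R)) \rtimes \overline{\Gamma}$ if and only if $\Lambda \actson Y$ is conjugate to an induction of $\overline{\Gamma} \actson \rP^{n-1}(\R)$ or of $\{\pm 1\} \cdot \Gamma \actson S^{n-1}$.
\end{enumerate}
\end{theorem}

\begin{example}
When $n \geq 5$ is odd, the actions of $\SL(n,\Z)$ on $\R^n$ and on $S^{n-1}$ are W$^*$-superrigid in the strictest sense: the only essentially free ergodic actions with a stably isomorphic crossed product are their inductions.
\end{example}

Two lines of earlier work on von Neumann algebras of higher rank lattices are close to ours. In \cite{BIP18}, uniqueness is proven among the weakly compact Cartan subalgebras, and in \cite{BH22}, the geometry of a lattice is recovered from the \emph{inclusion} of its group factor into a boundary crossed product. More recently, \cite{Op26} proved that the group factor of an ICC property (T) lattice remembers the lattice. Our theorems are about the bare crossed product. They are not a formal consequence of \cite{Op26}, whose results we do not use.

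The proof goes as follows. Let $M = \rL^\infty(\R^n) \rtimes \Gamma$. A second decomposition $M = B \rtimes \Lambda$ gives the comultiplication $\Delta : M \to M \ovt \rL(\Lambda)$ of \cite{PV09}. The stabilizer of a vector in $\R^n$ has semisimple rank $n-2$. After an induction, the plane waves $x \mapsto e^{i \xi(x)}$ commute with a copy of $\SL(n-1,\Z)$, which has that same rank. Our solidity theorem \ref{thm.solid} says that every escape to infinity lowers the available rank by one, and this leaves no room for the plane waves to escape. The same theorem restricts the direction in which their images oscillate. We deduce that $\Delta$ is governed by a commutative coupling, to which cocycle superrigidity applies.

Several ingredients have precedents. The rank one case of Theorem \ref{thm.solid} is essentially Ozawa's solidity argument \cite{Oz03}, which was brought to higher rank boundaries in \cite{BIP18}, and we treat normality in the spirit of \cite{DKP22}. The idea of inducing a lattice to its ambient group and then counting the Cartan gaps that open under escape appears in \cite{Op26}, as does the use of the symmetry of the comultiplication module. Our frequency measures are Tartar's H-measures \cite{Ta90}.

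Finally, in Theorem \ref{thm.classif}, we classify the factors up to isomorphism and compute outer automorphism groups. We do not prove uniqueness among \emph{all} Cartan subalgebras, and we do not treat the other flag manifolds of \cite{PV08}.

\section{Preliminaries}

Until the end of the proof of Theorem \ref{thm.main}, we fix $n \geq 5$ and a lattice $\Gamma_0 < \SL(n,\R)$, and we let $\Gamma$ be either $\Gamma_0$ or $\{\pm 1\} \cdot \Gamma_0$. We write
$$d = n-1 \; , \quad X = \R^n \setminus \{0\} \; , \quad A = \rL^\infty(X) \; , \quad M = A \rtimes \Gamma \; .$$
The canonical unitaries are $u_\ga$ and the trace $\Tr$ extends the Lebesgue integral. For a finite set $F \subset \Gamma$, we denote by $P_F$ the projection of $\rL^2(M)$ onto $\bigoplus_{\ga \in F} \rL^2(X) u_\ga$. Operators on $\rL^2(M)$ act on $\rL^2(M \ovt N)$ through the first tensor factor. We write $\cF_m$ for the manifold of full flags in $\R^m$. A spectral measure is a projection valued measure, and ucp means unital completely positive. We tacitly extend ucp maps from continuous to bounded Borel functions.

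We use the following known results.
\begin{itemize}
\item[(A)] The diagonal action $\Gamma \actson X \times X$ is ergodic and $M$ is non-amenable. Every $1$-cocycle for $\Gamma \actson X$ with values in the unitary group of a II$_1$ factor with separable predual is cohomologous to a group morphism. See \cite[Theorems 1.3 and 4.1, Lemma 5.6]{PV08}.
\item[(B)] Every extreme character of a lattice in $\PSL(n,\R)$ is finite dimensional or equal to $\delta_e$. This is due to Peterson \cite{Pe14}, see \cite[Theorem C]{BH19}. By property (T), there are only countably many finite dimensional ones. So, $\delta_e$ is the only character whose GNS representation is weakly mixing.
\item[(C)] The coefficients of a unitary representation of $\SL(m,\R)$ without non-zero invariant vectors vanish at infinity (Howe--Moore, \cite[Theorem 2.2.20]{Zi84}).
\item[(D)] The action $\Gamma \actson \cF_n$ is topologically amenable \cite[Theorem 5.4.1]{BO08}. So, the full C$^*$-crossed product $(A \otmin C(\cF_n)) \rtimes \Gamma$ is nuclear.
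\item[(E)] Let $P = \rL^\infty(Z) \rtimes \Sigma$ for an essentially free, ergodic, non-singular action. A Cartan subalgebra $B \subset P$ is unitarily conjugate to $\rL^\infty(Z)$ if and only if the basic construction $\rL^\infty(Z \times \Sigma) \rtimes \Sigma$ admits a normal $B$-central state. Indeed, a spectral projection of the density of such a state gives a $B$-$\rL^\infty(Z)$-subbimodule of $\rL^2(P)$ of finite right dimension, and Popa's criterion applies, see \cite[Theorem A.1]{Po01} and \cite[Theorems 2.3 and 2.5]{HV12}.
\end{itemize}

We will meet representations that are not normal. Let $P_0$ be a dense unital $^*$-subalgebra of a von Neumann algebra $P$ and let $\rho$ be a representation of $P_0$. The \emph{normal part} of $\rho$ is the largest invariant subspace on which $\rho$ extends to a normal representation of $P$. Its projection $p$ belongs to the center of $\rho(P_0)''$, and the extension takes values in $\rho(P_0)'' p$.

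\begin{lemma}\label{lem.corner}
Let $\cA$ be a C$^*$-algebra containing $P_0$ and let $\Psi$ be a ucp map from $\cA$ to a von Neumann algebra $\cN$. Assume that $\Psi|_{P_0}$ extends to a normal $^*$-homomorphism $\alpha : P \to \cN$ and that the minimal Stinespring representation $\rho$ of $\Psi$ generates an injective von Neumann algebra. Then, $\alpha$ is weakly nuclear and extends to a ucp map $\B(\rL^2(P)) \to \cN$.
\end{lemma}
\begin{proof}
Write $\Psi = V^* \rho(\cdot) V$. The range of $V$ lies in the normal part $p$ of $\rho|_{P_0}$. So, $\alpha$ is the composition of a normal $^*$-homomorphism $P \to p \rho(\cA)'' p$ and the normal ucp map $V^*(\cdot)V : p \rho(\cA)'' p \to \cN$. The algebra $p \rho(\cA)'' p$ is injective, hence semidiscrete.
\end{proof}

We also fix a group measure space decomposition $M = B \rtimes \Lambda$, with canonical unitaries $v_\lambda$. Since $B$ is maximal abelian and with expectation, $\Tr$ is semifinite on $B$. So, the comultiplication
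$$\Delta : M \to M \ovt \rL(\Lambda) : \Delta(b v_\lambda) = b v_\lambda \ot v_\lambda$$
is trace preserving. Put $\cH = \rL^2(M) \ot \ell^2(\Lambda)$. If $a_t \in M$ is a bounded sequence tending to $0$ weakly, then
\begin{equation}\label{eq.mixing}
\|K (\zeta \, \Delta(a_t))\| \to 0 \quad\text{for all $\zeta \in \cH$ and all compact $K \in \B(\rL^2(M))$.}
\end{equation}
Indeed, it suffices to take $\zeta \in v_\lambda \rL^2(B) \ot v_\mu$ and $K$ the projection onto a vector in $\rL^2(B) v_{\lambda'}$. Then, only one Fourier coefficient of $a_t$ contributes.

Denote by $y^r$ the operator of right multiplication by $y$. The formula $\cJ(\xi \ot v_\mu) = \xi^* \ot v_{\mu\lambda^{-1}}$, for $\xi \in \rL^2(B) v_\lambda$, defines an anti-unitary involution of $\cH$ satisfying
\begin{equation}\label{eq.flip}
\cJ (a \ot 1) \cJ = \Delta(a^*)^r \quad\text{and}\quad \cJ (1 \ot v_\mu) \cJ = 1 \ot v_\mu \quad\text{for all}\;\; a \in M, \mu \in \Lambda \; .
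\end{equation}

\section{Flag measures and the comultiplication}

Let $N$ be a tracial von Neumann algebra, $\cM = M \ovt N$, and let $\cM_0 \subset \cM$ be the algebraic crossed product of $A \ovt N$ by $\Gamma$. By a \emph{module}, we mean a representation of $\cM_0$ that is normal on $A \ovt N$. A \emph{flag measure} on a module is a $\Gamma$-covariant spectral measure on $\cF_n$ that commutes with $A \ovt N$. Given such a pair, we denote by $\cB$ the von Neumann algebra generated by $\cM_0$ and the flag measure, and by $p$ the projection onto the normal part. So, $\cM$ is normally represented in $p \cB p$. Note that $p$ need not commute with the flag measure.

\begin{definition}
Let $q \in \cM$ be a projection. A representation $\pi : \SL(m,\Z) \to \cU(q \cM q)$ is \emph{admissible} if for every module with a flag measure, there exists a ucp map $\Psi : C(\cF_m) \to q \, p \cB p \, q$ satisfying $\pi(\ga) \Psi(f) \pi(\ga)^* = \Psi(f \circ \ga^{-1})$ for all $\ga$ and $f$.
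\end{definition}

Our admissible representations all come from the following lemma. Its proof is short when $\Lambda$ is exact, but we make no assumption on $\Lambda$.

\begin{lemma}\label{lem.extend}
Let $N = \rL(\Lambda)$. For every module with a flag measure, $\Delta : M \to p \cB p$ extends to a ucp map $\B(\rL^2(M)) \to p \cB p$. In particular, there is a ucp map $C(\cF_n) \to p \cB p$ that commutes with $\Delta(A)$ and is equivariant for the unitaries $\Delta(u_\ga)$.
\end{lemma}
\begin{proof}
We let $C(\cF_n)$ act on $\rL^2(X) u_\ga \subset \rL^2(M)$ by evaluation at $\ga \cdot \mathfrak{f}$, for a fixed flag $\mathfrak{f}$. This representation is $\Gamma$-covariant and commutes with $A$, so that the second statement follows from the first. Denote by $\cA_\Gamma \subset \B(\rL^2(M))$ the C$^*$-algebra generated by $A$, $C(\cF_n)$ and the $u_\ga$. It is nuclear by (D).

Let $\cB_1 \subset \cB$ be generated by $A$, the $u_\ga$ and the flag measure. It commutes with $N$ and is injective by (D). Let $p_1 \in \cB_1$ be the projection onto the normal part for $M$, so that $p \leq p_1$. The normal representation $M \to p_1 \cB_1 p_1$ extends to a ucp map on $\B(\rL^2(M))$. Since $p_1 \cB_1 p_1$ is semidiscrete, we can multiply with $N$ and compress by $p$. This gives a ucp map
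$$\Psi_1 : \B(\rL^2(M)) \otmin N \to p \cB p$$
that agrees on $M \otmin N$ with the normal representation of $\cM$.

Let $B_1 = \ell^\infty(\Lambda,B)$ act by left multiplication on $\rL^2(M) = \bigoplus_\lambda \rL^2(B) v_\lambda$ and let $\cA_\Lambda$ be the C$^*$-algebra generated by $B_1$ and the $v_\lambda$. By Fell absorption, $b v_\lambda \mapsto b v_\lambda \ot v_\lambda$, $b \in B_1$, is a $^*$-homomorphism $\cA_\Lambda \to \B(\rL^2(M)) \otmin N$. Composing with $\Psi_1$, we get a ucp map $\cA_\Lambda \to p \cB p$ that agrees with $\Delta$ on the algebraic crossed product of $B$ by $\Lambda$. Let $\rho$ be its minimal Stinespring representation. It is normal on $B$, because $B$ is normalized by the generators of $\cA_\Lambda$. By Lemma \ref{lem.corner}, it remains to prove that $\rho(\cA_\Lambda)''$ is injective.

Put $D = \rho(B_1)''$, on which $\Lambda$ acts by $\Ad \rho(v_\lambda)$. Applying $\rho$ to every matrix entry, we get a ucp map $B_1 \rtimes \Lambda \to D \rtimes \Lambda$ between the von Neumann algebraic crossed products, which restricts to the natural normal embedding of $M = B \rtimes \Lambda$. Since $B_1 \rtimes \Lambda$ is of type I, this embedding extends to a ucp map on $\B(\rL^2(M))$, and in particular on $\cA_\Gamma$. By Lemma \ref{lem.corner}, the embedding $M \to D \rtimes \Lambda$ is weakly nuclear.

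So, the inclusion $C^*_r(\Lambda) \to D \rtimes \Lambda$ is a pointwise weak$^*$ limit of ucp maps $\vartheta_i$ factoring through matrix algebras. As in the proof of \cite[Theorem 5.1.6]{BO08}, we may assume that $\vartheta_i$ factors through the compression to $\ell^2(F_i)$ for a finite set $F_i \subset \Lambda$. Then, $\lambda \mapsto E_D(\vartheta_i(v_\lambda) v_\lambda^*)$ is a net of finitely supported, $D$-valued functions of positive type that tends to $1$ pointwise weak$^*$. By \cite[Th\'eor\`eme 3.3]{AD87}, the action of $\Lambda$ on $D'$, whose center is $D$, is amenable: there is an equivariant conditional expectation $\ell^\infty(\Lambda) \ovt D' \to D'$. Applying it to the functions $\lambda \mapsto \rho(v_\lambda) y \rho(v_\lambda)^*$, we get a conditional expectation of $D'$ onto $\rho(\cA_\Lambda)'$. Hence, $\rho(\cA_\Lambda)'$ and $\rho(\cA_\Lambda)''$ are injective.
\end{proof}

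We next describe how to induce from one subgroup of $\SL(m,\R)$ to another. Let $\Sigma < \SL(m,\R)$ be a lattice and $\Sigma' < \SL(m,\R)$ a countable subgroup. Equip $\Xi = \SL(m,\R)/\Sigma$ with its invariant probability measure, choose a Borel section $s : \Xi \to \SL(m,\R)$ and define the cocycle $c$ by $h s(\theta) = s(h\theta) c(h,\theta)$. Put $Q = \rL^\infty(\Xi) \rtimes \Sigma'$, with canonical unitaries $\mathsf{u}_h$. A representation $\pi : \Sigma \to \cU(q \cM q)$ gives the representation
\begin{equation}\label{eq.induce}
\pi' : \Sigma' \to \cU(q \cM q \ovt Q) : \pi'(h) = \sum_{\ga \in \Sigma} \pi(\ga) \ot \mathsf{u}_h \, 1_{\{\theta \, \mid \, c(h,\theta) = \ga\}} \; .
\end{equation}
Consider a module for $\cM \ovt Q$ with a flag measure, and view it first as a module for $\cM$. If $\Psi$ is a $\pi$-equivariant ucp map on $C(\cF_m)$ with values in the corresponding algebra $q\,p \cB p\,q$, then $\Psi$ commutes with $Q$. The cocycle relation shows that
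\begin{equation}\label{eq.inducePsi}
\Psi'(f) = \int_\Xi^\oplus \Psi\bigl( f(s(\theta) \, \cdot \,) \bigr) \, d\theta
\end{equation}
is $\pi'$-equivariant. It stays equivariant after compression to the normal part for $\cM \ovt Q$. Also, intersecting a flag with a fixed hyperplane is a Borel map $\cF_m \to \cF_{m-1}$, equivariant for the stabilizer of the hyperplane. This gives the following.

\begin{lemma}\label{lem.hereditary}
If $\Sigma = \SL(m,\Z)$, if $\pi$ is admissible and if $\Sigma'$ contains $\SL(m-1,\Z)$, then the restriction of $\pi'$ to $\SL(m-1,\Z)$ is admissible.
\end{lemma}

For $\xi \in \R^{n*}$, denote by $a_\xi \in A$ the plane wave $a_\xi(x) = e^{i \xi(x)}$.

\begin{proposition}\label{prop.source}
Take $\Sigma = \Gamma_0$ and $\Sigma' = \SL(n,\Z)$ above, and let $\xi(\theta) \in \R^{n*}$ be the first row of $s(\theta)$. The law of $\xi(\theta)$ is absolutely continuous. There exist a non-zero finite trace projection $q \in \Delta(A) \ovt \rL^\infty(\Xi)$ and an admissible representation $\pi$ of $\SL(d,\Z)$ in $q(M \ovt \rL(\Lambda) \ovt Q)q$ that takes values in $\Delta(M) \ovt Q$ and commutes with the unitaries
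$$\widetilde{a}_t = \int_\Xi^\oplus \Delta(a_{t \xi(\theta)}) \, d\theta \; , \quad t \in \N \; .$$
\end{proposition}
\begin{proof}
The law of $s(\theta)$ is a restriction of the Haar measure, whence the first statement. Let $\pi'$ be the representation of $\SL(n,\Z)$ that \eqref{eq.induce} associates with $\ga \mapsto \Delta(u_\ga)$. For $a \in A$, put $\iota(a) = \int^\oplus_\Xi \Delta(a(s(\theta) \, \cdot \,)) \, d\theta$. Then, $\iota$ is trace preserving and $\pi'(h) \iota(a) \pi'(h)^* = \iota(a \circ h^{-1})$.

Write the points of $\R^n$ as $(r,y) \in \R \times \R^d$, so that $\widetilde{a}_t = \iota(e^{itr})$. The group $\SL(d,\Z) \ltimes \Z^d < \SL(n,\Z)$ acts by $(\ga,k) \cdot (r,y) = (r,\ga y + rk)$. The set $E = \{(r,y) \mid r \in [1,2], \; y/r \in [0,1)^d\}$ is a fundamental domain for $\Z^d$ on $[1,2] \times \R^d$. So, with $q = \iota(1_E)$,
$$\pi(\ga) = \sum_{k \in \Z^d} q \, \pi'(\ga,k) \, q$$
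is a representation of $\SL(d,\Z)$ that commutes with $\widetilde{a}_t$.

Consider a module with a flag measure. By Lemma \ref{lem.extend} and \eqref{eq.inducePsi}, we get a $\pi'$-equivariant ucp map on $C(\cF_n)$ that commutes with $\iota(A)$. Push it forward to $\cF_d$ by intersecting with the hyperplane $r=0$, on which $\Z^d$ acts trivially, and multiply by $q$. The result is $\pi$-equivariant.
\end{proof}

\section{A solidity theorem for $\SL(m,\Z)$}

Let again $\cM = M \ovt N$ with $N$ an arbitrary tracial von Neumann algebra. A \emph{bimodule} is a Hilbert space with a left and a right module structure that commute. The projections onto the left and the right normal part commute with both actions. A vector is \emph{normal} if it lies in both normal parts. So, the normal vectors form an ordinary $\cM$-bimodule. Given $\pi : \Sigma \to \cU(q\cM q)$, a vector $k$ is \emph{$\pi$-central} if it is normal, $k = qkq$ and $\pi(\ga) k = k \pi(\ga)$ for all $\ga \in \Sigma$.

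\begin{definition}
Let $\bH$ be a locally compact second countable group and $\cO$ a standard Borel $\bH \times \bH$-space. A bimodule is \emph{measured in $\cO$} if we are given standard Borel $\Gamma$-spaces $Y,Y'$, Borel cocycles $\si : \Gamma \times Y \to \bH$ and $\si' : \Gamma \times Y' \to \bH$, and a spectral measure on $Y \times \cO \times Y'$ such that
\begin{itemize}
\item the spectral measure commutes with both actions of $A \ovt N$,
\item left multiplication by $u_\ga$ implements $(y,o,y') \mapsto (\ga y, (\si(\ga,y),e) \cdot o, y')$,
\item right multiplication by $u_\ga^*$ implements $(y,o,y') \mapsto (y, (e,\si'(\ga,y')) \cdot o, \ga y')$.
\end{itemize}
Let $\bL = \prod_i \PGL(k_i,\R)$ be a finite product, with flag manifold $\Fl(\bL) = \prod_i \cF_{k_i}$. A \emph{link} of rank $\sum_i (k_i-1)$ is a bimodule that is measured in the left-right $\bL \times \bL$-space $\bL$ and for which there is a $\Gamma$-equivariant Borel map $Y \times \Fl(\bL) \to \cF_n$. Here, $\Gamma$ acts on $Y \times \Fl(\bL)$ through $\si$.
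\end{definition}

\begin{example}\label{ex.basic}
Let $H$ be the group of matrices $\bigl(\begin{smallmatrix} 1 & v \\ 0 & \ell \end{smallmatrix}\bigr)$ with $v \in \R^{d*}$ and $\det \ell = \pm 1$. Choose a Borel map $x \mapsto g_x \in \SL(n,\R)$ with $g_x e_1 = x$. On $\rL^2(\cM)$, we have the left variable $x \in X$, the Fourier variable $\ga \in \Gamma$ and the right variable $x' = \ga^{-1} x$. The variable $h = g_x^{-1} \ga g_{x'}$ makes $\rL^2(\cM)$ measured in $H$, with $Y=Y'=X$ and $\si(\ga,x) = \si'(\ga,x) = g_{\ga x}^{-1} \ga g_x$. Through the quotient map $H \to \PGL(d,\R)$, it is a link of rank $d-1$. Indeed, a point $x$ and a flag in $\R^n/\R x$ determine a flag in $\R^n$.
\end{example}

Let $P,P' < \bL$ be proper parabolic subgroups with the same block sizes up to order. So, their quotients by the solvable radical are identified with one product $\bL_1$ of projective linear groups, of smaller rank than $\bL$. Let $D < P \times P'$ be the subgroup of pairs having the same image in $\bL_1$. We call an $\bL \times \bL$-space \emph{degenerate} if it has an equivariant Borel map to some $(\bL \times \bL)/D$. We need two examples.
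\begin{itemize}
\item The space $\bL \times \bL/P$, with $(g,g') \cdot (\ell,y) = (g \ell g'^{-1}, gy)$, is degenerate.
\item The group $\bL$ is open in a compact metrizable $\bL \times \bL$-space $\overline{\bL}$ whose boundary consists of finitely many orbits, all degenerate. For $\PGL(k,\R)$, this is the space of complete collineations \cite{Va84,DP83}: a boundary point consists of a non-trivial flag of images, a flag of kernels and projective isomorphisms between their successive quotients. In general, take the product.
\end{itemize}

\begin{lemma}\label{lem.degenerate}
A bimodule that is measured in a degenerate space, using the spaces and cocycles of a link of rank $\rho$, is itself a link of rank at most $\rho-1$.
\end{lemma}
\begin{proof}
Borel sections identify $(\bL \times \bL)/D$ with $\bL/P \times \bL_1 \times \bL/P'$. The first copy of $\bL$ acts on $\bL/P$ and, through a cocycle, by left translation on $\bL_1$. The second copy acts on $\bL/P'$ and by right translation on $\bL_1$. Put $Y_1 = Y \times \bL/P$ and $Y_1' = Y' \times \bL/P'$. Then, $Y_1 \times \Fl(\bL_1) \cong Y \times \Fl(\bL)$ as $\Gamma$-spaces.
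\end{proof}

Fix a free ultrafilter $\mathfrak{u}$ on $\N$.

\begin{lemma}\label{lem.limit}
Let $\cK$ be measured in a compact metrizable space $\cO$ on which $\bH \times \bH$ acts continuously. Let $k \in \cK$ be $\pi$-central and let $w_j \in \cU(q\cM q)$ commute with $k$ and with the range of $\pi$. Then, there exist a bimodule $\cK_\infty$ measured in $\cO$, with the same $Y,Y',\si,\si'$, and a $\pi$-central vector $k_\infty \in \cK_\infty$ under which the law of $o$ is the limit along $\mathfrak{u}$ of its laws under $w_j k$.

If $\cO_1 \subset \cO$ is an invariant Borel set, $1_{\cO_1} k_\infty$ is a $\pi$-central vector in a bimodule measured in $\cO_1$.
\end{lemma}
\begin{proof}
On the Hilbert space ultrapower $\cK^{\mathfrak{u}}$, we have commuting representations of the left and right copies of $A \ovt N$, of the bounded Borel functions on $Y$ and on $Y'$, and of $C(\cO)$. Let $\cK_\infty$ be the subspace on which the first two are normal and the next two are $\si$-additive. It is invariant under all five algebras and under both actions of $\Gamma$, and it carries a spectral measure on $Y \times \cO \times Y'$. For $f \in C(\cO)$, the Borel map $y \mapsto f((\si(\ga,y),e) \, \cdot \,) \in C(\cO)$ is a uniform limit of maps with countable range. So, by $\si$-additivity, left covariance passes to $\cK_\infty$. The same holds on the right.

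Put $k_j = w_j k = k w_j$. The right action commutes with the left action and with the variable $y$. So, all $k_j$ define the same functional as $k$ on the algebra generated by the left $\cM_0$ and the functions of $y$. By symmetry, the same is true on the right. Therefore, $k_\infty = (k_j)_j$ is a normal vector in $\cK_\infty$. Also, $\|a k_j\| = \|a k\|$ and $\|k_j a\| = \|k a\|$ for all $a \in \cM$. By approximation, $a k_\infty = (a k_j)_j$ and $k_\infty a = (k_j a)_j$. So, $k_\infty$ is $\pi$-central. Finally, $1_{\cO_1}$ commutes with both actions of $\cM_0$, and hence with their normal extensions.
\end{proof}

\begin{theorem}\label{thm.solid}
Let $m \geq 2$ and let $\pi : \SL(m,\Z) \to \cU(q \cM q)$ be admissible. A link of rank at most $m-2$ has no non-zero $\pi$-central vector.
\end{theorem}
\begin{proof}
Let $\cK$ be a link with group $\bL$ and denote its middle variable by $\ell$. Let $\lambda$ be the left regular representation of $\bL$. On $\cK_\si = \cK \ot \rL^2(\bL)$, consider the unitary $\Theta = \lambda(\ell)$ and define
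$$a \cdot \zeta = \Theta (a \ot 1) \Theta^* \zeta \quad\text{and}\quad \zeta \cdot a = \zeta (a \ot 1) \quad\text{for}\;\; a \in \cM_0 \; .$$
The new left action of $A \ovt N$ is the old one, while $u_\ga$ acts as $u_\ga \, \lambda(\si(\ga,y))$. Since the right action commutes with the variable $y$, we have defined a bimodule.

{\bf Claim.} The bimodule $\cK_\si$ has no non-zero $\pi$-central vector.

The variable $y$ and the position variable of $\rL^2(\bL)$ give a spectral measure on $Y \times \Fl(\bL)$ that is covariant for the new left action and commutes with the right action. Its image on $\cF_n$ is a flag measure. By admissibility, we find a $\pi$-equivariant ucp map $\Psi$ on $C(\cF_m)$ that commutes with the right action. A $\pi$-central unit vector $\zeta$ would give the $\SL(m,\Z)$-invariant probability measure $\langle \Psi(\cdot) \zeta,\zeta \rangle$ on $\cF_m$. No such measure exists, and the claim is proven.

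When $\bL$ is trivial, we have $\cK_\si = \cK$ and we are done. This covers the case $m=2$. We proceed by induction, for all $N$ at once. Let $m \geq 3$ and assume that $k \in \cK$ is a non-zero $\pi$-central vector.

Take a strictly positive $f \in \rL^2(\bL)$ and put $\varphi(g) = \langle \lambda(g) f,f \rangle$, a strictly positive continuous function on $\bL$. In $\cK_\si$, the vector $\Theta(k \ot f)$ lies in the left normal part and the vector $k \ot f$ lies in the right normal part. Let $\zeta_1$ and $\zeta_2$ be their projections onto the normal vectors. For $a,b \in \cM_0$, we have
$$\langle a \cdot \zeta_1, \zeta_2 \cdot b \rangle = \langle \Theta(ak \ot f), kb \ot f \rangle = \langle \varphi(\ell) \, a k, k b \rangle \; .$$
By separate continuity, the first and the last expression agree for all $a,b \in \cM$. In particular,
$$\langle \pi(\ga) \cdot \zeta_1 \cdot \pi(\ga)^* , \zeta_2 \rangle = \langle \varphi(\ell) \, \pi(\ga) k, \pi(\ga) k \rangle \; .$$
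By the claim, the left hand side is a coefficient of a unitary representation of $\SL(m,\Z)$ without non-zero invariant vectors. The induced representation of $\SL(m,\R)$ has no non-zero invariant vectors either. Put $h_0 = \operatorname{diag}(2,\ldots,2,2^{1-m})$. By (C),
\begin{equation}\label{eq.escape}
\int_\Xi \bigl\langle \varphi(\ell) \, \pi(c(h_0^j,\theta)) k \, , \, \pi(c(h_0^j,\theta)) k \bigr\rangle \, d\theta \to 0 \quad\text{when}\;\; j \to \infty \; .
\end{equation}

Define $\pi'$ and $Q$ by \eqref{eq.induce}, with $\Sigma = \SL(m,\Z)$ and $\Sigma' = \SL(m-1,\Z) \times \langle h_0 \rangle$. Then, $\cK \ot \rL^2(Q)$ is a link for $\cM \ovt Q$ and $k \ot 1$ is $\pi'$-central. Put $w_j = \pi'(h_0^j)$. By \eqref{eq.escape}, the law of $\ell$ under $w_j(k \ot 1)$ leaves every compact subset of $\bL$. Apply Lemma \ref{lem.limit} to $\overline{\bL}$ and the restriction of $\pi'$ to $\SL(m-1,\Z)$. Some boundary orbit has positive mass. By Lemma \ref{lem.degenerate}, we get a non-zero central vector for $\SL(m-1,\Z)$ in a link of rank at most $m-3$. By Lemma \ref{lem.hereditary}, this contradicts the induction hypothesis.
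\end{proof}

\section{The comultiplication gives a commutative coupling}

A bounded sequence $(\zeta_t)_{t \in \N}$ in $\rL^2(M \ovt N)$ is \emph{tight} if $\sup_t \|\zeta_t - P_F \zeta_t\| \to 0$ when $F \uparrow \Gamma$. We call it \emph{oscillating} if moreover $\|K \zeta_t\| \to 0$ for every compact operator $K$ on $\rL^2(M)$.

Put $\rP^* = \rP(\R^{n*})$. A function $\psi \in C(\rP^*)$ defines a Fourier multiplier $\psi(D)$ on $\rL^2(\R^n)$. We let it act on $\rL^2(M)$ by $\psi(D)(\eta u_\ga) = (\psi(D) \eta) u_\ga$. This representation of $C(\rP^*)$ is covariant for left multiplication by $u_\ga$ and commutes with $u_\ga^r$ and $P_F$. For $f \in C_c(X)$, the commutator $[\psi(D),f]$ is compact on $\rL^2(\R^n)$, see \cite[Lemma 1.7]{Ta90}. So, on oscillating sequences, $\psi(D)$ asymptotically commutes with left and with right multiplication by $C_c(X)$. In particular, an oscillating sequence has a \emph{frequency measure} on $X \times \rP^*$, given by
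$$f \ot \psi \mapsto \lim_{t \to \mathfrak{u}} \langle f \, \psi(D) \zeta_t,\zeta_t \rangle \; .$$
We call $\{(x,[\xi]) \mid \xi(x) = 0\}$ the \emph{tangential set}.

From now on, $\cM = M \ovt \rL(\Lambda)$, and $q$, $\pi$, $\widetilde{a}_t$, $\xi(\theta)$ are as in Proposition \ref{prop.source}.

\begin{proposition}\label{prop.waves}
Let $z \in \Delta(M)' \cap \cM$ be a non-zero projection. The sequence $k_t = z q \widetilde{a}_t \in \rL^2(\cM \ovt Q)$ is non-zero and oscillating. Its frequency measure vanishes on the tangential set.
\end{proposition}
\begin{proof}
Since $M$ is a factor, $zq \neq 0$. The vector $zq$ is $\pi$-central and the unitaries $q \widetilde{a}_t$ commute with $zq$ and with $\pi$. We show that every failure of the proposition gives a non-zero $\pi$-central vector in a link of rank at most $d-2$, contradicting Theorem \ref{thm.solid}.

Use the variables $x$, $x'$ and $h = \bigl(\begin{smallmatrix} 1 & v \\ 0 & \ell \end{smallmatrix}\bigr)$ of Example \ref{ex.basic} and put $\bL = \PGL(d,\R)$. The laws of $x$ and $x'$ under $k_t$ do not depend on $t$. If the laws of $\ell$ are not tight, we apply Lemma \ref{lem.limit} to $\overline{\bL}$ and a suitable subsequence, and Lemma \ref{lem.degenerate} gives the contradiction. So, the laws of $\ell$ are tight.

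Take $(\eta,\ell)$ with $\eta = v \ell^{-1} \in \R^{d*}$ as coordinates on $H$. Left multiplication by an element with entries $v_1,\ell_1$ maps $\eta$ to $(\eta+v_1)\ell_1^{-1}$. Right multiplication by that element maps $\eta$ to $\eta + v_1 \ell_1^{-1} \ell^{-1}$. So, the action of $H \times H$ extends continuously when we add to $\R^{d*}$ its hyperplane at infinity $\rP(\R^{d*})$, and the added set maps equivariantly to the degenerate space $\bL \times \rP(\R^{d*})$. Let $\cO$ be the one point compactification of this partial compactification of $H$. If the laws of $\eta$ are not tight, a limit law on $\cO$ charges the added set, and Lemmas \ref{lem.limit} and \ref{lem.degenerate} give the contradiction. So, the laws of $h$ are tight. Since $\ga = g_x h g_{x'}^{-1}$, the sequence $k_t$ is tight. It is oscillating by \eqref{eq.mixing}, applied for almost every $\theta$.

Let $\cK_0$ be the closure of the oscillating sequences in the ultrapower of $\rL^2(\cM \ovt Q)$. Write $N = \rL(\Lambda) \ovt Q$. The space $\cK_0$ is invariant under $P_F$, $\psi(D)$ and the left and right actions of $C_c(X)$, $N$ and $\Gamma$. On $\cK_0$, the operators $\psi(D)$ commute with both actions of $C_c(X)$ and $N$. Let $\cK_1 \subset \cK_0$ be the subspace on which these two actions extend normally to $A \ovt N$. With the extended actions, $\cK_1$ is a bimodule with a spectral measure for the variables $(x,\ga,[\xi])$. The variable $[\xi]$ is covariant for the left action and invariant for the right action. As in Lemma \ref{lem.limit}, $(k_t)_t$ is a $\pi$-central vector in $\cK_1$.

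The spectral projection of the tangential set commutes with both actions. On its range, $[\xi \circ g_x]$ is a point of $\rP(\R^{d*})$, so that this range is measured in the degenerate space $\bL \times \rP(\R^{d*})$. By Lemma \ref{lem.degenerate} and Theorem \ref{thm.solid}, the component of $(k_t)_t$ in this range is zero.
\end{proof}

We view $A$ and $\rL(\Lambda)$ as acting on $\cH = \rL^2(\cM)$ by left multiplication and put
$$\cE = (A \ovt \rL(\Lambda))' \quad\text{and}\quad \cD = \cE \cap (\Delta(A)^r)' \; .$$
The algebra $\cE$ is generated by $\cM^r$ and the projections $P_F$. It has the canonical trace
\begin{equation}\label{eq.trace}
\Tr_1(y) = \Tr_{\cM^r} \Bigl( \sum_{\ga \in \Gamma} u_\ga y u_\ga^* \Bigr) \quad\text{for}\;\; y \in \cE_+ \; ,
\end{equation}
which measures the dimension of left $A \ovt \rL(\Lambda)$-submodules. The commuting representations $u_\ga$ and $U_\ga = \Delta(u_\ga^*)^r$ of $\Gamma$ normalize $\cD$ and preserve $\Tr_1$. By \eqref{eq.flip}, $\cJ$ normalizes $\cD$, exchanges $u_\ga$ and $U_\ga$, and exchanges the subalgebras $A$ and $\Delta(A)^r$ of the center $\cZ(\cD)$. A projection in $\cZ(\cD)$ that commutes with all $u_\ga$ and $U_\ga$ is of the form $z^r$ with $z \in \Delta(M)' \cap \cM$.

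\begin{proposition}\label{prop.semifinite}
The trace $\Tr_1$ is semifinite on $\cD$.
\end{proposition}
\begin{proof}
The supremum of the finite trace projections in $\cD$ is central and invariant. So, it is of the form $1-z^r$. Assume that $z \neq 0$. The $a_\xi$ generate $A$. So, the continuous representation $\xi \mapsto \Ad \Delta(a_\xi)^r$ of $\R^{n*}$ on $z^r \rL^2(\cE) z^r$ has no non-zero invariant vector, and its spectral measure has no atom at $0$. Since $\xi(\theta)$ has an absolutely continuous law, the Riemann--Lebesgue lemma implies that
$$\int_\Xi \Tr_1 \bigl( y_1 \, \Ad \Delta(a_{t\xi(\theta)})^r (y_2) \bigr) \, d\theta \to 0 \quad\text{for all}\;\; y_1,y_2 \in z^r \rL^2(\cE) z^r \; .$$
Let $F \subset \Gamma$ be finite, let $C \subset X$ have finite measure and let $\zeta \in \cH z$. Take $y_1 = z^r 1_C P_F z^r$, which is bounded and of finite trace. Let $y_2$ approximate in $\rL^1(\cE)$ the density of the vector functional of $\zeta$. Letting $C \uparrow X$ afterwards, we get
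$$\int_\Xi \|P_F (\zeta \, \Delta(a_{t \xi(\theta)}))\|^2 \, d\theta \to 0 \; .$$
Approximating $zq \in \rL^2(\Xi,\cH z)$ by step functions, we find that $\|P_F k_t\| \to 0$ for every $F$. This contradicts Proposition \ref{prop.waves}.
\end{proof}

Write $\cZ(\cD) = \rL^\infty(\Omega)$. We call the actions of $\Gamma$ on $\Omega$ given by $u_\ga$ and by $U_\ga$ the first and the second action. The inclusion $A \subset \cZ(\cD)$ gives a map $x : \Omega \to X$ that is equivariant for the first action and invariant for the second.

\begin{theorem}\label{thm.coupling}
Each of the two actions of $\Gamma$ on $\Omega$ is essentially free and admits a fundamental domain.
\end{theorem}
\begin{proof}
Because of $\cJ$, it suffices to treat the first action. It is essentially free, since it is so on $X$. Define, as a weak limit,
$$\Phi(\psi) = \lim_{t \to \mathfrak{u}} \int_\Xi \bigl(\Delta(a_{t\xi(\theta)})^r\bigr)^* \; \psi(D) \; \Delta(a_{t\xi(\theta)})^r \, d\theta \quad\text{for}\;\; \psi \in C(\rP^*) \; .$$
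This is a ucp map, equivariant for the unitaries $u_\ga$.

{\bf Step 1.} The map $\Phi$ takes values in $\cZ(\cD)$.

By Proposition \ref{prop.semifinite}, there is a dense set of vectors $\zeta \in \cH$ whose functional on $\cE$ is dominated by a multiple of $\Tr_1(e_0 \, \cdot \,)$ for some finite trace projection $e_0 \in \cD$. The same domination then holds for all $\zeta \Delta(a)$, $a \in \cU(A)$. So, for every $\zeta \in \cH$, bounded strongly convergent nets in $\cE$ converge uniformly on the set $\zeta \Delta(\cU(A))$. Together with \eqref{eq.mixing}, it follows that $\zeta_t = \zeta \Delta(a_{t\xi})$ is oscillating for all $\xi \neq 0$.

Hence, $\|[\psi(D),y] \zeta_t\| \to 0$ when $y$ belongs to the $^*$-algebra generated by the $P_F$ and by right multiplication with $C_c(X)$, $\rL(\Lambda)$ and the $u_\ga$. Let $\zeta'_t$ be a second sequence of the same form. By Kaplansky density and the uniform convergence, $\langle [\psi(D),y] \zeta_t,\zeta'_t \rangle \to 0$ for every $y \in \cE$. Since $\cD$ commutes with $\Delta(A)^r$, we conclude that $\Phi(\psi)$ commutes with $\cD$, and in particular with $\Delta(A)^r$. In the same way, it commutes with left multiplication by $C_c(X)$ and $\rL(\Lambda)$. This proves Step 1.

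So, $\Phi$ is given by probability measures $\mu_\om$ on $\rP^*$, depending equivariantly on $\om \in \Omega$ for the first action. For $x \in X$, identify $\{[\xi] \mid \xi(x) \neq 0\}$ with the affine hyperplane $\bA_x = \{\xi \mid \xi(x) = 1\}$. Let $\mu'_\om$ be the restriction of $\mu_\om$ to $\bA_{x(\om)}$. Let $\nu_\om$ be a convex combination, with fixed positive weights, of the measures $\mu'_{\om'}$, where $\om'$ runs through the orbit of $\om$ under the second action. Then, $\om \mapsto \nu_\om$ is equivariant for the first action and the measure class of $\nu_\om$ is invariant for the second.

{\bf Step 2.} Almost surely, $\nu_\om \neq 0$.

The set where $\nu_\om = 0$ is invariant under both actions, so that it defines a projection $z^r$. For $\zeta \in \cH z$, the sequence $(\theta \mapsto \zeta \Delta(a_{t\xi(\theta)}))_t$ has frequency measure $f \ot \psi \mapsto \langle f \, \Phi(\psi) \zeta,\zeta \rangle$, which is concentrated on the tangential set. Frequency measures are additive over partitions of $\Xi$ and depend continuously on the sequence. Approximating $zq$ by step functions, it follows that the frequency measure of $zq\widetilde{a}_t$ is concentrated on the tangential set. By Proposition \ref{prop.waves}, $z=0$.

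{\bf Step 3.} Almost surely, $\nu_\om$ is not concentrated on a proper affine subspace of $\bA_{x(\om)}$.

Let $W_\om$ be the smallest affine subspace carrying $\nu_\om$. It is invariant for the second action. If $y \in \cZ(\cD)$ is invariant for the second action, then $\cJ y \cJ \in \cM^r$. By \eqref{eq.flip}, the weight $y \mapsto \Tr_{\cM^r}(\cJ y \cJ)$ is invariant for the first action and restricts to the Lebesgue integral on $A$. If Step 3 fails, we disintegrate this weight over $X$ and find an equivariant family $(m_x)_{x \in X}$ of non-zero finite measures on the proper affine subspaces of $\bA_x$. By ergodicity, their mass is constant. Then,
$$\int_{\Gamma_0 \backslash \SL(n,\R)} g^{-1} \cdot m_{g e_1} \, dg$$
is a non-zero finite measure on the proper affine subspaces of $\bA_{e_1}$ that is invariant under the stabilizer of $e_1$. This stabilizer contains all translations of $\bA_{e_1}$, so that no such measure exists.

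{\bf Step 4.} Normalize $\nu_\om$ to be a probability measure. By Lusin's theorem, $\Omega$ is, up to a null set, a countable union of sets $\Omega_i$ on which $(x(\om),\nu_\om)$ stays in a compact set of pairs $(x,\nu)$, with $\nu$ a probability measure on $\bA_x$ that is not concentrated on a proper affine subspace. We claim that only finitely many $\ga$ satisfy $\ga \Omega_i \cap \Omega_i \neq \emptyset$. Otherwise, we find $\ga_j \to \infty$ and $(x_j,\nu_j) \to (x,\nu)$ in the compact set such that the sequence $\ga_j \nu_j$ is tight in $\R^{n*}$. Along a subsequence, the maps $\xi \mapsto \xi \circ \ga_j^{-1}$, divided by their norms, converge to a non-zero linear map. Tightness forces $\nu$ to be concentrated on its kernel, which meets $\bA_x$ in a proper affine subspace. This proves the claim. An essentially free action with this property admits a fundamental domain.
\end{proof}

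\section{Uniqueness of Cartan and W$^*$-superrigidity theorems}

\subsection{Proof of Theorem \ref{thm.cartan}}

We deduce Theorem \ref{thm.cartan} from the following case of it.

\begin{theorem}\label{thm.main}
The Cartan subalgebra $B \subset M$ is unitarily conjugate to $A$.
\end{theorem}

We need one more lemma. Its first lines follow the boundary argument for the unique trace property in \cite{BKKO14}.

\begin{lemma}\label{lem.vanish}
Let $(\phi_x)_{x \in X}$ be a measurable family of states on $C^*_r(\Gamma)$ satisfying $\phi_{gx}(g \ga g^{-1}) = \phi_x(\ga)$ for all $g,\ga \in \Gamma$ and almost all $x$. Then, $\phi_x(\ga) = 0$ for all $\ga \neq \pm 1$ and almost all $x$.
\end{lemma}
\begin{proof}
Extend $\phi_x$ measurably to a state on $C(\rP^{n-1}(\R)) \rtimes_r \Gamma$ and let $\nu_x$ be the corresponding measure on $\rP^{n-1}(\R)$. It suffices to find, for almost every $x$, elements $\ga_j \in \Gamma$ such that $\ga_j^{-1} \nu_{\ga_j x} \to \delta_{[x]}$. Indeed, we then get an extension of $\phi_x$ that restricts to the point evaluation at $[x]$. It has $C(\rP^{n-1}(\R))$ in its multiplicative domain, and hence vanishes on every $\ga$ that moves $[x]$.

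Write $\nu_x = \alpha_x \delta_{[x]} + \nu'_x$ with $\nu'_x(\{[x]\}) = 0$. Let $E \subset X$ be a compact set on which $x \mapsto (\alpha_x,\nu'_x)$ is continuous. Consider the unipotent flow $\mathsf{n}_t(y) = y + t y_2 e_1$. By Poincar\'e recurrence in $\Gamma_0 \backslash \SL(n,\R)$, for almost every $g$ with $x = g e_1 \in E$, there exist $t_j \to \infty$ and $\ga_j \in \Gamma_0$ such that $g_j = \ga_j g \mathsf{n}_{t_j}$ converges to $g$ and $\ga_j x = g_j e_1 \in E$. By Fubini's theorem, we may also assume that $g^{-1} \nu'_x$ gives measure zero to the hyperplane $y_2 = 0$. Off this hyperplane, $\mathsf{n}_t$ converges to the constant $[e_1]$, locally uniformly. Since $g_j^{-1} \nu'_{\ga_j x} \to g^{-1} \nu'_x$, we get that
$$\ga_j^{-1} \nu'_{\ga_j x} = g \, \mathsf{n}_{t_j} \, g_j^{-1} \nu'_{\ga_j x} \to (1-\alpha_x) \delta_{[x]} \; .$$
The atom at $[\ga_j x]$ is mapped to $[x]$. By Lusin's theorem, the sets $E$ exhaust $X$.
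\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Inducing the action of $\Lambda$ to $\Lambda * \mathbb{F}_2$ replaces $B \subset M$ by its tensor product with $\ell^\infty(\N) \subset \B(\ell^2(\N))$. The same operation does not change $A \subset M$ up to isomorphism. So, by (E), we may assume that $N = \rL(\Lambda)$ is a II$_1$ factor.

{\bf Step 1. Construction of a cocycle.} By Proposition \ref{prop.semifinite}, $\Tr_1$ and $\Tr_2 = \Tr_1(\cJ \cdot \cJ)$ are faithful normal semifinite traces on $\cD$, invariant under all $u_\ga$ and $U_\ga$. Their Radon--Nikodym derivative is central and invariant. So, we find a non-zero projection $z \in \Delta(M)' \cap \cM$ with $z^r \in \cZ(\cD)$ and a constant $\kappa$ such that $\Tr_1 \leq \kappa \Tr_2$ on $\cD z^r$.

By Theorem \ref{thm.coupling}, take a projection $e \in \cZ(\cD)$ with $\sum_\delta U_\delta e U_\delta^* = z^r$. When $C \subset X$ has finite measure, \eqref{eq.flip} and \eqref{eq.trace} give
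$$\Tr_1(1_C e) \leq \kappa \Tr_1\bigl(\Delta(1_C)^r \cJ e \cJ\bigr) \leq \kappa \Tr_{\cM}(\Delta(1_C)) < \infty \; .$$
So, $e\cH$ is a direct integral over $X$ of $N$-modules of finite dimension. The formula
$$W_\ga = \sum_{\delta \in \Gamma} e \, U_\delta u_\ga \, e$$
defines a unitary representation of $\Gamma$ on $e \cH$ that commutes with $N$, is covariant for $A$ and normalizes $e \cZ(\cD)$. Each summand is of the form $y W_\ga$ for a projection $y \in e\cZ(\cD)$.

By ergodicity, the dimension of the fibers is constant. So, $e\cH = \rL^2(X) \ot \cH_0$ for an $N$-module $\cH_0$ whose commutant $P$ is a II$_1$ factor, and $W$ is given by a $1$-cocycle $\Gamma \times X \to \cU(P)$. By (A), we may choose the identification such that
$$(W_\ga \zeta)(x) = \rho(\ga) \, \zeta(\ga^{-1} x)$$
for a group morphism $\rho : \Gamma \to \cU(P)$. The abelian algebra $e \cZ(\cD)$ lies between $A$ and $A \ovt P$. So, it is the direct integral of abelian subalgebras $C_x \subset P$ satisfying $C_{\ga x} = \rho(\ga) C_x \rho(\ga)^*$.

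{\bf Step 2. The group $\rho(\Gamma)$ is not relatively compact.} Assume that its closure $K$ is compact. The subalgebras of $P$, identified with their Jones projections, form a separable metrizable $K$-space, which has a $K$-invariant metric. The distance between $C_x$ and $C_y$ is essentially constant by (A), and hence zero by separability. So, $C_x$ is essentially equal to one algebra $C$, normalized by $K$. Then, $\cN = (C \cup K)' \subset \B(\cH_0)$ is injective and contains $N$.

Extend the action of $\cN$ from $e\cH$ to $\cH z = \bigoplus_\delta U_\delta e \cH$ so that it commutes with the $U_\delta$. It then commutes with $\cZ(\cD)$ and with the $u_\ga$, and hence with $M \ot 1$ and $\Delta(M)^r$. A conditional expectation of $\B(\cH z)$ onto $\cN'$ maps the commutant of $M \ot 1$ into the commutant of $M \ovt N$, which is $(z \cM z)^r$. We compress by $z^r$ first and apply the trace preserving expectation onto $(z\Delta(M))^r$ afterwards. This gives a conditional expectation of $(M \ot 1)' \subset \B(\cH)$ onto $\Delta(M)^r$. But $(M \ot 1)'$ contains the type I algebra generated by $\Delta(M)^r$ and $1 \ot \ell^\infty(\Lambda)$. So, $M$ is amenable, contradicting (A).

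{\bf Step 3. A wandering subspace.} By Step 2, there is a non-zero projection $f$ in the center of $\rho(\Gamma)''$ such that $f\rho$ is weakly mixing. If $-1 \in \Gamma$, we may assume that $\rho(-1) f = \pm f$. Then, $f \rho \ot \overline{f \rho}$ is a weakly mixing representation of the image $\overline{\Gamma}$ of $\Gamma$ in $\PSL(n,\R)$. By (B), its character is $\delta_e$. So, it generates the C$^*$-algebra $C^*_r(\overline{\Gamma})$, which is a quotient of $C^*_r(\Gamma)$.

Since $C_x$ is abelian, $a \ot \overline{b} \mapsto \tau(E_{C_x}(a) E_{C_x}(b)^*)$ is a state on $P \otmin \overline{P}$. Therefore,
$$\phi_x(\ga) = \|E_{C_x}(f \rho(\ga))\|_2^2$$
is a positive functional on $C^*_r(\Gamma)$. We have $\phi_{gx}(g\ga g^{-1}) = \phi_x(\ga)$ and, by ergodicity, $\phi_x(e)$ is constant. By Lemma \ref{lem.vanish},
\begin{equation}\label{eq.orth}
E_{C_x}(f \rho(\ga)) = 0 \quad\text{for all $\ga \neq \pm 1$ and almost all $x$.}
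\end{equation}

Replace $\cH$ by the direct sum of infinitely many copies, so that $\cH_0$ contains the $P$-module $\rL^2(P)$. Let $X_+$ be a half-space if $-1 \in \Gamma$, and $X_+ = X$ otherwise. Define $\cK$ as the closed linear span of the vectors
$$U_\delta \, y \, (\eta \ot f) \quad\text{with}\;\; \delta \in \Gamma, \;\; y \in \cZ(\cD), \;\; \eta \in \rL^2(X_+) \; .$$
Then, $\cK$ is non-zero and invariant under $A$ and $\Delta(M)^r$. The scalar product of a spanning vector of $u_\ga \cK$ and a spanning vector of $\cK$ is of the form
$$\langle y W_\ga (\eta \ot f), \eta' \ot f \rangle = \int_X \eta(\ga^{-1} x) \, \overline{\eta'(x)} \; \tau(y_x \, \rho(\ga) f) \, dx$$
with $y \in e \cZ(\cD)$. It vanishes for $\ga \neq \pm 1$ by \eqref{eq.orth}, and for $\ga = -1$ by the choice of $X_+$. So, $u_\ga \cK \perp \cK$ for all $\ga \neq 1$.

{\bf Step 4. End of the proof.} The subspace $\cH_1 = \bigoplus_\ga u_\ga \cK$ is invariant under $M \ot 1$ and $\Delta(M)^r$. On $\cH_1$, the action of $M \ot 1$ extends to a normal representation of $\rL^\infty(X \times \Gamma) \rtimes \Gamma$ that commutes with $\Delta(M)^r$. The vectors $\zeta \in \rL^2(B) \ot \ell^2(\Lambda)$ satisfy $(b \ot 1) \zeta = \zeta \Delta(b)$ for all $b \in B$, and they generate $\cH$ under $\Delta(M)^r$. So, one of them, in one of the copies of $\cH$, has a non-zero projection onto $\cH_1$. This projection satisfies the same relation and thus defines a normal $B$-central state on $\rL^\infty(X \times \Gamma) \rtimes \Gamma$. We conclude by (E).
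\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cartan}]
Now, $\Gamma$ is a lattice in $\SL(n,\R)$. Write $A_T = \rL^\infty(\R^n/T)$ and $M_T = A_T \rtimes \Gamma_T$. When $T = \{1\}$, we are done by Theorem \ref{thm.main}. When $T = \{\pm 1\}$, the orbit equivalence relation of $\Gamma_T \actson \R^n/T$ is the restriction to a half-space of the one of $\{\pm 1\} \cdot \Gamma \actson \R^n$. Both are ergodic and of type II$_\infty$. So, they are isomorphic and Theorem \ref{thm.main} applies again.

In general, put $T_0 = T \cap \{\pm 1\}$ and $|T| = \{|t| \mid t \in T\}$. Note that $\Gamma_T = \Gamma_{T_0}$. The Maharam extension of $\Gamma_T \actson \R^n/T$ is the action on $(\R^n \times \R_+)/T$, where $t \cdot (x,r) = (tx,|t|^{-1} r)$. So, the continuous core of $M_T$ is $\rL^\infty(\R_+/|T|) \ovt M_{T_0}$, and $M_T$ sits inside through the natural inclusion $M_T \subset M_{T_0}$.

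Let $M_T = B \rtimes \Lambda$ be a group measure space decomposition. The core does not depend on the choice of a weight. So, it is also the crossed product of the Maharam extension of the action of $\Lambda$. Taking the ergodic decomposition, we find a group measure space Cartan subalgebra $B_0 \subset M_{T_0}$ that contains $B$. By the first paragraph and (E), $\rL^\infty(\R^n/T_0 \times \Gamma_T) \rtimes \Gamma_T$ has a normal $B_0$-central state. Its restriction to $\rL^\infty(\R^n/T \times \Gamma_T) \rtimes \Gamma_T$ is normal and $B$-central. By (E), $B$ is unitarily conjugate to $A_T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.superrigid}}

\begin{proof}[Proof of Theorem \ref{thm.superrigid}]
Assume that $\rL^\infty(Y) \rtimes \Lambda$ is stably isomorphic with $M_T$. Since $M_T$ is infinite, it is isomorphic with the crossed product of $\Lambda \times \Z \actson Y \times \Z$. By Theorem \ref{thm.cartan} and \cite{FM77}, the actions $\Lambda \actson Y$ and $\Gamma_T \actson \R^n/T$ are stably orbit equivalent. Conversely, stably orbit equivalent actions have stably isomorphic crossed products. The essentially free ergodic actions that are stably orbit equivalent with $\Gamma_T \actson \R^n/T$ are listed in \cite[Theorem 5.8]{PV08}, with $k=1$. For $T = \{1\}$, $\R_+$ and $\R^*$, that list is the one in the theorem.
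\end{proof}

\section{Classification up to isomorphism}

Theorem \ref{thm.cartan} turns the classification of equivalence relations in \cite{PV08} into a classification of factors. We denote by $\Char(\Gamma)$ the group of morphisms from $\Gamma$ to the circle.

\begin{theorem}\label{thm.classif}
Let $n \geq 5$ and $n' \geq 2$. Let $\Gamma < \SL(n,\R)$ and $\Gamma' < \SL(n',\R)$ be lattices. Put $M = \rL^\infty(\R^n) \rtimes \Gamma$.
\begin{enumerate}
\item $M \cong \rL^\infty(\R^{n'}) \rtimes \Gamma'$ if and only if $n=n'$ and $\Gamma$, $\Gamma'$ are conjugate in $\GL(n,\R)$.
\item $\rL^\infty(\rP^{n-1}(\R)) \rtimes \overline{\Gamma} \cong \rL^\infty(\rP^{n'-1}(\R)) \rtimes \overline{\Gamma'}$ if and only if $n=n'$ and $\overline{\Gamma}$, $\overline{\Gamma'}$ are conjugate in $\PGL(n,\R)$.
\item $\Out(M) \cong \Char(\Gamma) \rtimes \bigl(\cN_{\GL(n,\R)}(\Gamma)/\Gamma\bigr)$.
\item A non-zero finite corner of $M$ is a II$_1$ factor with fundamental group $\R_+$ and finite outer automorphism group. It has a Cartan subalgebra, but no group measure space Cartan subalgebra.
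\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm.cartan}, an isomorphism as in 1 or 2 can be unitarily perturbed so that it preserves the Cartan subalgebras. It then gives an orbit equivalence, and 1 and 2 follow from \cite[Theorems 6.2 and 6.3]{PV08}.

Put $\cR = \cR(\Gamma \actson \R^n)$. For the same reason, and by \cite{FM77}, $\Out(M)$ is an extension of $\Out(\cR)$ by the first cohomology of $\cR$ with values in the circle. By \cite[Theorem 6.2]{PV08}, $\Out(\cR) = \cN_{\GL(n,\R)}(\Gamma)/\Gamma$. By (A), the cohomology group is $\Char(\Gamma)$: every class contains a character, and a non-trivial character is not a coboundary because the diagonal action on $\R^n \times \R^n$ is ergodic. The normalizer of $\Gamma$ acts on $M$ by automorphisms, which splits the extension. This proves 3.

An element $g$ of the normalizer scales the trace by $|\det g|^{\pm 1}$. So, the fundamental group of a finite corner is $\R_+$, and its outer automorphism group is the part of $\Out(M)$ where $|\det g| = 1$. This group is finite, because $\Gamma$ has finite abelianization and finite index in its normalizer in $\SL(n,\R)$. Finally, a group measure space decomposition of a finite corner would come from a probability measure preserving action. No action in the list of Theorem \ref{thm.superrigid}.1 has this property.
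\end{proof}

\end{document}
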